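\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage,hyperref}
\usepackage{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\zeros}{\mathbf{0}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Parallel Double Greedy in an Optimal Number of Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how many parallel rounds of function evaluations are needed to maximize a non-negative submodular function on $n$ elements. We give an algorithm that achieves a $1/2-\eps$ approximation in $O(\log(1/\eps))$ rounds, where the best previous bound was $O(1/\eps)$. We also obtain the exact ratio $1/2$ in $O(\log n)$ rounds. A matching lower bound shows that the adaptive complexity of the problem is $\Theta(\log\min\{1/\eps,n\})$ for all sufficiently small $\eps\ge 0$. The same bounds hold for continuous diminishing-returns (DR) functions, for which the algorithm is deterministic.
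\end{abstract}

\section{Introduction}

A set function $f$ on a ground set $V$ of size $n$ is submodular if the marginal value $f(S\cup\{i\})-f(S)$ of an element $i\notin S$ can only decrease as $S$ grows. We consider the problem of maximizing a non-negative submodular function without constraints, which contains maximum cut and maximum directed cut as special cases. Feige, Mirrokni, and Vondr\'ak~\cite{FMV} showed that no ratio above $1/2$ is achievable with polynomially many value queries. The double greedy algorithm of Buchbinder, Feldman, Naor, and Schwartz~\cite{BFNS} attains $1/2$, and it has been extended to continuous DR-submodular functions~\cite{NRW}.

Double greedy handles the elements one at a time. Following Balkanski and Singer~\cite{BS}, we measure this sequential dependence by the \emph{adaptivity} of an algorithm: the number of rounds of queries it makes, when the queries of a round may depend only on the answers from earlier rounds. A random set gives a $1/4$ approximation with no queries, and one round suffices for $1/3$~\cite{FMV}. Ene, Nguy\~{\^e}n, and Vladu~\cite{ENV} obtained $1/2-\eps$ in $O(\log(1/\eps)/\eps)$ rounds for DR-submodular functions. Independently, Chen, Feldman, and Karbasi~\cite{CFK} obtained $1/2-\eps$ in $O(1/\eps)$ rounds given the multilinear extension, and in $\tilde O(1/\eps)$ rounds given only values of $f$. To our knowledge, $O(1/\eps)$ has remained the best bound (see~\cite{AUV} for a recent account), and no lower bound that grows as $\eps\to0$ was known.

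\medskip\noindent
{\bf Our contribution.} We reduce the number of rounds exponentially, and we show that no further asymptotic improvement is possible. Throughout, $M$ denotes the maximum value of $f$. The algorithms do not need to know $M$.

\begin{theorem}\label{thm:upper}
Let $\eps\in(0,1/2)$.
\begin{enumerate}
\item[(a)] There is a deterministic algorithm that, for a DR-submodular $f:[0,1]^n\to\R_+$, finds a point of value at least
\[ \left(\tfrac12-\eps\right)M+\tfrac14\bigl(f(\zeros)+f(\ones)\bigr). \]
It uses $O(\log(1/\eps))$ rounds and $O(\log(1/\eps)/\eps)$ evaluations of $f$ and $\nabla f$ in total.
\item[(b)] There is a randomized algorithm that, for a submodular $f:2^V\to\R_+$, achieves the same guarantee in expectation. It uses $O(\log(1/\eps))$ rounds and $O(n\eps^{-6}\log(n/\eps))$ value queries.
\item[(c)] In both settings, the ratio $1/2$ itself can be achieved with $O(\log n)$ rounds and polynomially many queries (deterministically in the first, in expectation in the second).
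\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:lower}
There is a constant $c_0>0$ such that the following holds for all sufficiently large $n$ and all $1\le r\le c_0\log_2 n$. Every randomized algorithm that makes at most $\exp(n^{1/3})$ queries in $r$ rounds has approximation ratio at most $\frac12-2^{-r/c_0}$. This holds both for submodular set functions with a value oracle and for DR-submodular functions with value and gradient oracles.
\end{theorem}

\begin{corollary}
There is a constant $\eps_0>0$ such that, for all $\eps\in[0,\eps_0]$ and all sufficiently large $n$, the number of rounds needed for a $1/2-\eps$ approximation with polynomially many queries is $\Theta(\log\min\{1/\eps,n\})$, in both settings. For $\eps=0$ it is $\Theta(\log n)$.
\end{corollary}

Theorem~\ref{thm:upper}(a) keeps the evaluation bound of~\cite{ENV}. For fixed $\eps$, the query bound in (b) exceeds the linear bound of~\cite{CFK} by a factor of $\log n$. We have not optimized any of the constants.

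\medskip\noindent
{\bf Related work.} Li, Liu, and Vondr\'ak~\cite{LLV} proved that polynomially many rounds in $1/\eps$ are needed to come within $\eps$ of $1-1/e$ for monotone functions under a cardinality constraint, and they asked whether the unconstrained problem behaves similarly. As evidence to the contrary, they showed that if a random set has expected value at most $(1/2-\delta)M$, then $O(1/\delta^2)$ rounds give a $1/2+\Omega(\delta^2)$ approximation. Our results answer their question for worst-case instances.

\subsection{Our techniques}

The algorithms of~\cite{ENV,CFK} move two points toward each other from $\zeros$ and $\ones$, and they recompute the direction whenever the gradients have changed by about $\eps$. This is the source of the $1/\eps$. We instead move both points along straight lines to a target $z$, and we search for the target. The double greedy analysis then shows that $z$ is a $1/2$ approximation up to two terms per coordinate: a surplus, and a signed residual that measures how far $z$ is from the double greedy rule (Lemma~\ref{lem:certificate}). Both terms depend on the gradient only through its averages along the two lines. These averages are Lipschitz in $z$ with an absolute constant, in a suitable coordinate-wise scaling, however irregular the gradient is (Lemma~\ref{lem:lipschitz}).

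It is enough for the residuals to cancel on average over several targets. We give a dynamic that achieves this with \emph{geometrically decreasing} weights. Each step passes its residual on to the next step, which has smaller weight, so the residual left after $O(\log(1/\eps))$ steps is negligible (Lemma~\ref{lem:dynamics}). Each step is defined by a contractive fixed-point equation. We solve all of these equations together in a pipeline, in $O(\log(1/\eps))$ rounds.

For the lower bound, each element receives a hidden string of $m$ signs, and the last sign says whether the element is in a near-optimal set. The objective is essentially the cut function of a graph on these strings, with edge weights given by an Ising model on a ladder. We add a small linear term that depends on the first two signs. Because the first and last signs are correlated, this term raises the optimum by $2^{-O(m)}$. Solutions that ignore the last sign gain much less from it. Finally, we perturb the function so that each round reveals at most one more sign.

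Several ingredients come from earlier work. Shrinking the cube by $\eps$ to bound the gradients is from~\cite{ENV}. Balancing double greedy errors over time is the approach of~\cite{RW,HLS} to the online problem. Averages of the gradient along a ray are used in~\cite{ZDCHY}, and Aggarwal and Lu~\cite{AL} prove a comparison inequality at a prescribed point, related to Lemma~\ref{lem:certificate}, using coordinate-by-coordinate paths. Solving a differential equation in parallel by Picard iteration is a known tool in sampling~\cite{SL,ACV}. The lower bound builds on the symmetry gap method~\cite{FMV,V} and on the layered instances of~\cite{BS,LLV}.

\medskip\noindent
{\bf Paper outline.} Section~\ref{sec:dynamics} introduces the dynamic, and Section~\ref{sec:algorithm} implements it in parallel to prove Theorem~\ref{thm:upper}(a). Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}. The appendix proves parts (b) and (c) of Theorem~\ref{thm:upper}.

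\section{Preliminaries}

We assume that functions on $[0,1]^n$ are continuously differentiable. Such a function $f$ is \emph{DR-submodular} if $\nabla f(x)\ge\nabla f(y)$ whenever $x\le y$. It is then concave along every non-negative direction, and its restriction to $\{0,1\}^n$ is a submodular set function. Conversely, the multilinear extension of a submodular set function is DR-submodular. Its value at $x$ is the expected value of a random set that contains each $i$ independently with probability $x_i$.

\medskip\noindent
{\bf Basic notation.} Inequalities, products, quotients, absolute values, maxima ($\vee$), and minima ($\wedge$) of vectors are coordinate-wise. We write $\ones_S$ for the indicator vector of $S$. The map $\clip$ projects every coordinate onto $[-1/2,1/2]$; it does not increase $\ell_\infty$ distances.

We need the following simple facts, the last of which is from~\cite{ENV}.

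\begin{lemma}\label{lem:basic}
Let $f:[0,1]^n\to\R_+$ be DR-submodular and let $\eps\in(0,1/2)$.
\begin{enumerate}
\item[(a)] If $x\le y$ or $y\le x$, then $f((1-t)x+ty)\ge(1-t)f(x)$ for all $t\in[0,1]$.
\item[(b)] $f(\eps\ones+(1-2\eps)z)\ge(1-2\eps)f(z)$ for all $z\in[0,1]^n$.
\item[(c)] $\norm{\nabla f(\eps\ones)\vee\zeros}_1\le M/\eps$ and $\norm{\nabla f((1-\eps)\ones)\wedge\zeros}_1\le M/\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from concavity and $f(y)\ge0$. For (b), let $x=\frac{1-2\eps}{1-\eps}z$. By (a), we have $f(x)\ge\frac{1-2\eps}{1-\eps}f(z)$ and $f((1-\eps)x+\eps\ones)\ge(1-\eps)f(x)$. For (c), every set $S$ satisfies $M\ge f(\eps\ones_S)-f(\zeros)\ge\eps\ip{\nabla f(\eps\ones)}{\ones_S}$. The second bound is the first one applied to $x\mapsto f(\ones-x)$.
\end{proof}

\section{Discounted Double Greedy Dynamics}\label{sec:dynamics}

Let $g:[0,1]^n\to\R_+$ be DR-submodular with maximum value $M_g$. A vector $s\in[-1/2,1/2]^n$ represents the target $z=z(s)=(\ones+s)/2\in[1/4,3/4]^n$. We define
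\begin{align*}
A(s)&=\int_0^1\nabla g(tz)\,dt, & B(s)&=-\int_0^1\nabla g(\ones-t(\ones-z))\,dt,\\
W(s)&=A(s)+B(s), & D(s)&=A(s)-B(s),
\end{align*}
and the \emph{residual}
\[ R(s)=D(s)-sW(s)=(\ones-s)A(s)-(\ones+s)B(s). \]
By DR-submodularity, $A(s)\ge\nabla g(z)\ge-B(s)$, so $W(s)\ge\zeros$. We let $w=W(\zeros)$.

\begin{lemma}\label{lem:certificate}
For every $s\in[-1/2,1/2]^n$ and $o\in[0,1]^n$,
\[ 8g(z(s))-4g(o)-2g(\zeros)-2g(\ones)\ \ge\ \sum_i\bigl(2s_iD_i(s)+(1-2o_i)R_i(s)\bigr). \]
Moreover, $\norm{w}_1\le4M_g$.
\end{lemma}
\begin{proof}
Integrating along the two segments gives $g(z)-g(\zeros)=\ip{z}{A}$ and $g(z)-g(\ones)=\ip{\ones-z}{B}$. Therefore
\begin{equation}\label{eq:gain}
2g(z)-g(\zeros)-g(\ones)=\frac12\sum_i(W_i+s_iD_i).
\end{equation}
Setting $s=\zeros$ gives the bound on $w$.

Now let $p(t)=(1-t)o+tz$. We have $tz\le p(t)\le\ones-t(\ones-z)$, and the velocity of $p$ is $z-o=(\ones-o)z-o(\ones-z)$. We bound $\nabla g(p(t))$ from below by the gradient on the upper segment, and from above by the gradient on the lower segment. This gives
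\[ g(z)-g(o)\ge-\sum_i\bigl((1-o_i)z_iB_i+o_i(1-z_i)A_i\bigr). \]
Since $4z_iB_i=W_i-s_iD_i-R_i$ and $4(1-z_i)A_i=W_i-s_iD_i+R_i$, we obtain
\[ 4g(z)-4g(o)\ge\sum_i\bigl(-W_i+s_iD_i+(1-2o_i)R_i\bigr). \]
Adding twice (\ref{eq:gain}) completes the proof.
\end{proof}

If $R(s)=\zeros$, then $s_iD_i=s_i^2W_i\ge0$ and $z(s)$ is a $1/2$ approximation. We will not look for a root of $R$, but we will use that $R$ varies slowly.

\begin{lemma}\label{lem:lipschitz}
For all $s,s'\in[-1/2,1/2]^n$, we have $\frac23w\le W(s)\le2w$ and
\[ |R(s)-R(s')|\le10\,\norm{s-s'}_\infty\, w. \]
\end{lemma}
\begin{proof}
Let $z=z(s)$ and $z'=z(s')$. Suppose that $\theta\in(0,1]$ satisfies $\theta z'\le z$ and $\theta(\ones-z')\le\ones-z$. For $t\le\theta$ we have $\nabla g(tz')\ge\nabla g((t/\theta)z)$, and for $t>\theta$ we have $\nabla g(tz')\ge\nabla g(z')$. Integrating, and arguing symmetrically for $B$, we get
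\begin{equation}\label{eq:theta}
A(s')\ge\theta A(s)+(1-\theta)\nabla g(z'),\qquad B(s')\ge\theta B(s)-(1-\theta)\nabla g(z').
\end{equation}
Thus $W(s')\ge\theta W(s)$. We may take $\theta=2/3$ when $s=\zeros$ and $\theta=1/2$ when $s'=\zeros$. This proves the first claim.

Let $\delta=\norm{s-s'}_\infty$. Then $\theta=1/(1+2\delta)$ is admissible, and (\ref{eq:theta}) gives
\[ A(s)-A(s')\le2\delta\bigl(A(s')-\nabla g(z')\bigr)\le2\delta W(s')\le4\delta w. \]
The same bound holds for $B$, and with $s$ and $s'$ exchanged. The second claim now follows from
\[ R(s)-R(s')=(\ones-s)(A(s)-A(s'))-(\ones+s)(B(s)-B(s'))-(s-s')W(s').\qedhere \]
\end{proof}

Our dynamic is a discretization of $\dot s=s+R(s)/w$, constrained to $[-1/2,1/2]^n$, in which time $t$ has weight $e^{-t}$. Fix the step size $h=1/60$ and the weights $p_k=(1+h)^{-k}$. Let $\hat w$ be a positive vector with $\frac34w\le\hat w\le\frac54w$. We consider sequences such that $s^0=\zeros$ and
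\begin{equation}\label{eq:dynamics}
s^k=\clip\Bigl((1+h)s^{k-1}+h\,\frac{R(s^k)}{\hat w}+e^k\Bigr),\qquad k=1,\dots,K.
\end{equation}
The vectors $e^k$ are errors. The equation is implicit, since $R$ is evaluated at the new point $s^k$. Because of this, the constant step size causes no loss.

\begin{lemma}\label{lem:dynamics}
If (\ref{eq:dynamics}) holds, then for every $o\in[0,1]^n$,
\[ \sum_{k=1}^Khp_k\Bigl(g(z(s^k))-\frac{g(o)}2-\frac{g(\zeros)+g(\ones)}4\Bigr)\ \ge\ -M_g\Bigl(p_K+2\sum_{k=1}^Kp_k\norm{e^k}_\infty\Bigr). \]
\end{lemma}
\begin{proof}
Fix a coordinate and omit its index. Write $R^k,D^k,W^k$ for the values at $s^k$. Let $L^k$ be $\hat w$ times the amount removed by clipping, so that
\begin{equation}\label{eq:step}
hR^k=\hat w\bigl(s^k-(1+h)s^{k-1}\bigr)+L^k-\hat we^k,\qquad 2s^kL^k=|L^k|.
\end{equation}
Since $(1+h)p_k=p_{k-1}$, the weighted residuals telescope:
\begin{equation}\label{eq:residual}
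\Bigl|\sum_khp_kR^k\Bigr|\le\frac{p_K\hat w}2+\sum_kp_k\bigl(|L^k|+\hat w|e^k|\bigr).
\end{equation}
Next we bound the surplus $2s^kD^k=2W^k(s^k)^2+2s^kR^k$. Lemma~\ref{lem:lipschitz} gives $2W^k\ge\hat w$. Using (\ref{eq:step}) and then $2s^ks^{k-1}\le(s^k)^2+(s^{k-1})^2$, we get
\begin{align*}
2hs^kD^k&\ge(2+h)\hat w(s^k)^2-2(1+h)\hat ws^ks^{k-1}+|L^k|-\hat w|e^k|\\
&\ge\hat w\bigl((s^k)^2-(1+h)(s^{k-1})^2\bigr)+|L^k|-\hat w|e^k|.
\end{align*}
After multiplying by $p_k$ and summing, the squares telescope to $p_K\hat w(s^K)^2\ge0$. The terms $|L^k|$ cancel those in (\ref{eq:residual}). Since $|1-2o|\le1$, it follows that
\[ \sum_khp_k\bigl(2s^kD^k+(1-2o)R^k\bigr)\ge-\hat w\Bigl(\frac{p_K}2+2\sum_kp_k|e^k|\Bigr). \]
We sum over the coordinates and apply Lemma~\ref{lem:certificate}, which also gives $\norm{\hat w}_1\le5M_g$.
\end{proof}

\section{Parallel Algorithm}\label{sec:algorithm}

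We first replace $f$ by a better conditioned function $g$. Let
\[ \tilde f(z)=f(\eps\ones+(1-2\eps)z),\qquad \Gamma_i=\max\{\nabla_i\tilde f(\zeros),-\nabla_i\tilde f(\ones)\}. \]
Then $|\nabla_i\tilde f|\le\Gamma_i$ everywhere, and $\sum_i\Gamma_i\le2M/\eps$ by Lemma~\ref{lem:basic}(c). Coordinates with $\Gamma_i=0$ do not affect $\tilde f$, so we fix them arbitrarily and ignore them. We define
\begin{equation}\label{eq:g}
g(z)=\tilde f(z)+\eps^2\sum_i\Gamma_iz_i(1-z_i).
\end{equation}
This function is non-negative and DR-submodular, and $0\le g-\tilde f\le\eps M/2$. The added term contributes exactly $\eps^2\Gamma_i$ to $W_i$, so $w_i\ge\eps^2\Gamma_i>0$.

A \emph{$j$-estimate} at $s$ is a pair of vectors $\hat A,\hat B$ such that $|\hat A-A(s)|$ and $|\hat B-B(s)|$ are at most $2^{-j}w/8$. The algorithm in Figure~\ref{fig:algo} accesses $g$ only through such estimates. It solves the equations (\ref{eq:dynamics}) by fixed-point iteration, with the $k$-th equation running three rounds behind the previous one. Later equations have smaller weights, so they are solved less accurately.

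\begin{figure}[t]
\begin{algorithmic}[1]
\Procedure{PipelinedDoubleGreedy}{$g,\eps$}
\State $J\gets\lceil\log_2(1/\eps)\rceil$, \ $K\gets50J$, \ $J_k\gets J-\lfloor k/100\rfloor$ for $0\le k\le K$
\State $\hat w\gets\hat A+\hat B$, where $(\hat A,\hat B)$ is a $0$-estimate at $\zeros$
\State $s^0,s^1,\dots,s^K\gets\zeros$
\For{$t=1,\dots,3K+J$}
\ForAll{$k\in\{1,\dots,K\}$ with $1\le t-3k\le J_k$, in parallel}
\State compute a $(t-3k)$-estimate $(\hat A,\hat B)$ at $s^k$
\State $\hat R\gets(\ones-s^k)\hat A-(\ones+s^k)\hat B$
\State $s^k\gets\clip\bigl((1+h)s^{k-1}+h\hat R/\hat w\bigr)$
\EndFor
\EndFor
\State \Return $z(s^1),\dots,z(s^K)$
\EndProcedure
\end{algorithmic}
\caption{The parallel algorithm. In each iteration $t$, all right-hand sides use the values from the beginning of the iteration.}
\label{fig:algo}
\end{figure}

\medskip\noindent
{\bf Implementation of the estimates.} We use Riemann sums on a geometric grid.

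\begin{lemma}\label{lem:estimate}
For $0\le j\le J$, a $j$-estimate can be computed in one round with $O(2^j\log(1/\eps))$ evaluations of $\nabla f$.
\end{lemma}
\begin{proof}
Let $\gamma=2^{-j}/48$. Let $t_l=(1+\gamma)^{-l}$ for $0\le l\le N$, where $N$ is the first index with $t_N\le\gamma\eps^2$, and let $t_{N+1}=0$. Then $N=O(2^j\log(1/\eps))$. We set $\hat A=\sum_{l=0}^N(t_l-t_{l+1})\nabla g(t_lz)$.

Fix $i$ and let $a(t)=\nabla_ig(tz)-\nabla_ig(z)$. This function is non-negative and non-increasing. It satisfies $a(0)\le4\Gamma_i\le4w_i/\eps^2$, and its integral $I$ over $[0,1]$ is at most $W_i(s)\le2w_i$. Let $\hat I=\sum_{l=0}^N(t_l-t_{l+1})a(t_l)$, so that $A_i-\hat A_i=I-\hat I$. Since $t_{l-1}-t_l\le(1+\gamma)(t_l-t_{l+1})$ for $1\le l\le N$,
\[ \hat I\le I\le\sum_{l=1}^N(t_{l-1}-t_l)a(t_l)+t_Na(0)\le(1+\gamma)\hat I+4\gamma w_i. \]
Hence $0\le I-\hat I\le6\gamma w_i=2^{-j}w_i/8$. The estimate for $B$ is symmetric.
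\end{proof}

\medskip\noindent
{\bf Analysis of the approximation guarantee.} The vector $\hat w$ satisfies $\frac34w\le\hat w\le\frac54w$. Lemma~\ref{lem:lipschitz} therefore shows that $s\mapsto hR(s)/\hat w$ is $\frac14$-Lipschitz in $\ell_\infty$. Also, a $j$-estimate at $s$ gives $|\hat R-R(s)|\le2^{-j}\hat w/3$.

\begin{lemma}\label{lem:pipeline}
The final vectors $s^k$ satisfy (\ref{eq:dynamics}) with $\norm{e^k}_\infty\le2^{-J_k}$.
\end{lemma}
\begin{proof}
Let $s^{k,j}$ be the value of $s^k$ after iteration $3k+j$. Thus $s^{k,0}=\zeros$, and $s^{k,j}$ is the final value for all $j\ge J_k$. For $k\ge1$ and $1\le j\le J_k$,
\[ s^{k,j}=\clip\bigl((1+h)s^{k-1,j+2}+h\hat R/\hat w\bigr), \]
where $\hat R$ comes from a $j$-estimate at $s^{k,j-1}$.

We show by induction on $k$, and then on $j\ge1$, that $d_{k,j}:=\norm{s^{k,j}-s^{k,j-1}}_\infty\le2^{-j}$. This is immediate if $k=0$, $j=1$, or $j>J_k$. Otherwise,
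\[ d_{k,j}\le(1+h)d_{k-1,j+2}+\frac{d_{k,j-1}}4+\frac h3\bigl(2^{-j}+2^{-j+1}\bigr)\le\Bigl(\frac{1+h}4+\frac12+h\Bigr)2^{-j}\le2^{-j}. \]
Since $J_{k-1}\le J_k+1$, the last update of $s^k$ uses the final value of $s^{k-1}$. So (\ref{eq:dynamics}) holds with $e^k=h(\hat R-R(s^k))/\hat w$, where $\hat R$ is the vector used in that update. We have $\norm{e^k}_\infty\le\frac h32^{-J_k}+\frac14d_{k,J_k}\le2^{-J_k}$.
\end{proof}

\begin{lemma}\label{lem:guarantee}
Let $k\in\{1,\dots,K\}$ be chosen with probability proportional to $p_k$. Then
\[ \E\,g(z(s^k))\ge\bigl(\tfrac12-O(\eps)\bigr)M_g+\tfrac14\bigl(g(\zeros)+g(\ones)\bigr). \]
\end{lemma}
\begin{proof}
Since $(1+h)^{50}>2$, we have $p_K\le2^{-J}\le\eps$, and so $\sum_khp_k=1-p_K\ge1/2$. Since $2^{1/100}<1+h$,
\[ \sum_kp_k2^{-J_k}\le2^{-J}\sum_k\bigl(2^{1/100}/(1+h)\bigr)^k=O(\eps). \]
The claim follows from Lemmas~\ref{lem:dynamics} and~\ref{lem:pipeline}, with $o$ a maximizer of $g$.
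\end{proof}

For Theorem~\ref{thm:upper}(a), we evaluate $f$ at the $K$ points $\eps\ones+(1-2\eps)z(s^k)$ and return the best one. By Lemma~\ref{lem:basic}(b) and (\ref{eq:g}), we have $g\ge(1-2\eps)f$ and $\tilde f\ge g-\eps M/2$. Lemma~\ref{lem:guarantee} then shows that the returned value is at least $(\frac12-O(\eps))M+\frac14(f(\zeros)+f(\ones))$. Dividing $\eps$ by a constant gives the stated guarantee.

\medskip\noindent
{\bf Analysis of the number of rounds.} The main loop takes $3K+J=O(\log(1/\eps))$ rounds. Three more rounds compute $\Gamma$, $\hat w$, and the final values. Each $s^k$ requires one $j$-estimate for each $1\le j\le J_k$, and $\sum_k\sum_{j\le J_k}2^j=O(2^J)=O(1/\eps)$. By Lemma~\ref{lem:estimate}, the total number of evaluations is $O(\log(1/\eps)/\eps)$. This proves Theorem~\ref{thm:upper}(a).

\section{Lower Bound}\label{sec:lower}

This section is independent of Sections~\ref{sec:dynamics} and~\ref{sec:algorithm} and has its own notation. The letters $c,C$ denote positive absolute constants that may change from line to line.

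\subsection{The graph on types}

For $m\ge2$, a \emph{type} is a vector $v\in\Omega_m=\{\pm1\}^m$. Let $u_k(v)=(v_k+v_{k+1})/2$ and $\lambda=3/2$. We define a probability distribution on pairs of types by
\[ \nu_m(v,v')=\frac1{Z_m}\,\mathbb{I}[v_m\ne v'_m]\;\lambda^{\sum_{k=1}^{m-1}u_k(v)u_k(v')}, \]
where $Z_m$ is the normalizing constant. It is invariant under exchanging $v$ and $v'$, and under negating both. Its positive entries are at least $c^m$. Let $\pi_m$ be its marginal.

For functions $y,y':\Omega_m\to\R$, let
\[ H_m(y,y')=\E_{\nu_m}[y(v)y'(v')],\qquad \norm y=\E_{\pi_m}|y|. \]
For every symmetric bilinear form $Q$ we abbreviate $Q(y)=Q(y,y)$. Let $V_j$ be the space of functions that depend only on $v_1,\dots,v_j$. Let $P_j$ be the conditional expectation onto $V_j$ under $\pi_m$, and let $\dist(y,V_j)$ be the $\ell_\infty$ distance from $y$ to $V_j$.

\begin{lemma}\label{lem:graph}
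\begin{enumerate}
\item[(a)] If $y\in V_1$, then $H_m(y,y')=H_m(y,P_2y')$ for all $y'$.
\item[(b)] For $m\ge3$, there are four linear maps $T_a:\R^{\Omega_m}\to\R^{\Omega_{m-1}}$ with non-negative coefficients such that
\[ H_m(y,y')=\frac14\sum_aH_{m-1}(T_ay,T_ay'). \]
They satisfy $\norm{T_ay}\le C\norm y$ and $\norm{T_ay}_\infty\le C\norm y_\infty$ for all $y$, and $\norm{T_ay}\ge c\norm y$ for $y\ge0$. Moreover, $T_aV_j\subseteq V_{j-1}$ for $j\ge2$, and $P_{j-1}T_a=T_aP_j$ for $j\ge3$.
\item[(c)] For $m\ge3$, every value of $(v_1,v_2,v'_1,v'_2)$ and every value of $(v_1,v_2,v_3)$ has probability at least $c$ under $\nu_m$.
\item[(d)] $H_m(y)\ge0$ for all $y\in V_{m-1}$.
\item[(e)] The correlation $\beta_m=\E_{\pi_m}[v_1v_m]$ satisfies $|\beta_m|\ge c^m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For fixed $v$, the exponent in $\nu_m$ is linear in $v'$, and the coefficient of $v'_1$ is $u_1(v)/2$. Hence the law of $v'_1$ given $v$ depends only on $(v_1,v_2)$. Thus $\E[y(v')\mid v]\in V_2$ for $y\in V_1$, which gives (a).

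(b) For $u,u'\in\{-1,0,1\}$, we have
\[ \lambda^{uu'}=1+\tfrac5{12}uu'+\tfrac1{12}u^2u'^2=\frac14\sum_{a\in\{\pm1\}^2}\rho_a(u)\rho_a(u'), \]
where $\rho_a(u)=1+a_1\sqrt{5/12}\,u+a_2\sqrt{1/12}\,u^2\in[0.06,2]$. Write $v=(v_1,v^-)$ and define
\[ (T_ay)(v^-)=\sqrt{Z_{m-1}/Z_m}\sum_{v_1=\pm1}\rho_a(u_1(v))\,y(v). \]
The formula for $H_m$ follows. So does $T_aV_j\subseteq V_{j-1}$, since $u_1$ depends only on $v_1,v_2$. We have $Z_m/Z_{m-1}\in[4/\lambda,4\lambda]$ and
\[ \frac{\pi_m(v)}{\pi_{m-1}(v^-)}=\frac{Z_{m-1}}{Z_m}\,\E\Bigl[\sum_{v'_1=\pm1}\lambda^{u_1(v)(v'_1+v'_2)/2}\Bigr], \]
where $(v'_2,\dots,v'_m)$ is drawn from $\nu_{m-1}$ conditioned on $v^-$. This ratio lies in $[c,C]$, which gives the norm bounds. By the proof of (a), it depends only on $v_1,v_2,v_3$. So for $j\ge3$, the law of $(v_{j+1},\dots,v_m)$ given $(v_1,\dots,v_j)$ under $\pi_m$ equals its law given $(v_2,\dots,v_j)$ under $\pi_{m-1}$. This proves $P_{j-1}T_a=T_aP_j$.

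(c) Changing $v_1,v_2,v'_1,v'_2$ changes $\nu_m$ by a factor of at most $\lambda^4$, which proves the first claim. The second follows from $\pi_m(v)\ge c\,\pi_{m-1}(v^-)$ and the first claim for $m-1$ (or, if $m=3$, the full support of $\pi_2$).

(d) By (b), it suffices to consider $m=2$. The matrix of $H_2$ on $V_1$ is $Z_2^{-1}\left(\begin{smallmatrix}2&5/3\\5/3&2\end{smallmatrix}\right)$, which is positive definite.

(e) Let $a_k=(v_k-v'_k)/2$ and $b_k=(v_k+v'_k)/2$. Exactly one of $a_k,b_k$ is non-zero, and $a_m=v_m$. By symmetry, $\beta_m=\E[a_1a_m]$. Also,
\[ u_k(v)u_k(v')=\tfrac14\bigl((b_k+b_{k+1})^2-(a_k+a_{k+1})^2\bigr). \]
Condition on the set of $k$ with $a_k=0$. If it contains $1$, then $a_1a_m=0$. If it contains some $k>1$, then negating $a_1,\dots,a_{k-1}$ preserves the probability, so $a_1a_m$ has conditional mean zero. If it is empty, that is, if $v'=-v$, then the products $a_ka_{k+1}$ are independent with mean $(\lambda^{-1}-1)/(\lambda^{-1}+1)=-1/5$. Hence $|\beta_m|=5^{-(m-1)}\Pr[v'=-v]\ge c^m$.
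\end{proof}

\subsection{Hiding the later coordinates}

The second-order terms of $H_m$ would reveal the types at once. We remove these terms near each subspace $V_j$, while keeping all second derivatives non-negative.

\begin{lemma}\label{lem:hide}
For every $m\ge3$ and $\xi\in(0,1)$, there are $\delta\ge\xi c^m$ and a $C^2$ function $G:\R^{\Omega_m}\to\R$ such that:
\begin{enumerate}
\item[(i)] all second partial derivatives of $G$ are non-negative;
\item[(ii)] $|G(y)-H_m(y)|\le\xi$ whenever $\norm y_\infty\le2$;
\item[(iii)] if $1\le j\le m-2$ and $\dist(y,V_j)<\delta$, then $G(y)=G(P_{j+1}y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct functions $G_\ell$ on $\R^{\Omega_\ell}$ for $\ell=2,\dots,m$ and take $G=G_m$. Near $V_1$, the function $G_\ell$ will equal a quadratic form $Q_\ell$ with strictly positive coefficients. A function $N_\ell$ will measure how near we are.

\smallskip\noindent\emph{The quadratic forms.} On $\R^{\Omega_2}$ let $S(y)=\sum_vv_2y(v)$, which vanishes on $V_1$. Let $\alpha$ be half the smallest positive entry of $\nu_2$. Define
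\[ Q_2(p,q)=H_2(p,q)+\alpha S(p)S(q),\qquad Q_\ell(p,q)=H_\ell(P_2p,P_2q)\quad(\ell\ge3). \]
All coefficients of $Q_2$ are at least $\alpha$. Together with Lemma~\ref{lem:graph}(a) and (c), this shows that $Q=Q_\ell$ satisfies, for every $\ell\ge2$,
\begin{equation}\label{eq:Q}
\begin{gathered}
|Q(p,q)|\le C\norm p\norm q,\qquad Q(p,q)\ge c\norm p\norm q\ \text{ if }p,q\ge0,\\
Q(p,q)=H_\ell(p,q)\ \text{ if }p\in V_1.
\end{gathered}
\end{equation}
Also, $Q_\ell(p,q)=Q_\ell(P_2p,P_2q)$. For $\ell\ge3$, let $\tilde Q_\ell(p,q)=\frac14\sum_aQ_{\ell-1}(T_ap,T_aq)$. By Lemma~\ref{lem:graph}(b), this form also satisfies (\ref{eq:Q}), and it depends only on $P_3p$ and $P_3q$. The difference $E_\ell=Q_\ell-\tilde Q_\ell$ therefore vanishes when either argument is in $V_1$. With $d=P_3-P_1$, we obtain
\begin{equation}\label{eq:E}
|E_\ell(p,q)|=|E_\ell(dp,dq)|\le C\norm{dp}_\infty\norm{dq}_\infty,\qquad\norm{dp}_\infty\le C\norm p,
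\end{equation}
where the last bound uses Lemma~\ref{lem:graph}(c).

\smallskip\noindent\emph{The functions $N_\ell$.} Fix an even $C^2$ function $\phi$ that vanishes on $[-1,1]$, with $0\le\phi''\le2$ everywhere and $\phi''=2$ outside $[-2,2]$. Let $\phi_\tau(t)=\tau^2\phi(t/\tau)$, so that $\max\{|t|-2\tau,0\}^2\le\phi_\tau(t)\le t^2$.

Let $\kappa<1$ and $\Lambda>2$ be absolute constants and let $\tau\in(0,1)$; all three are chosen below. Set $\tau_2=\tau$ and $\tau_\ell=\tau_{\ell-1}\sqrt{\kappa/\Lambda}$. Define
\[ N_2(y)=\phi_{\tau_m}(S(y)),\qquad N_\ell(y)=\sum_{b\in\{\pm1\}^3}\phi_{\tau_m}\bigl((dy)(b)\bigr)+\kappa\sum_aN_{\ell-1}(T_ay). \]
Here we view $dy\in V_3$ as a function on $\{\pm1\}^3$. Choose $\kappa$ so that $4\kappa\norm{T_ap}\norm{T_aq}\le\frac12\norm p\norm q$ for all $\ell,a,p,q$. By induction, the second directional derivatives of $N_\ell$ are then bounded uniformly in $\ell$:
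\begin{equation}\label{eq:N}
|\partial_p\partial_qN_\ell|\le C\norm p\norm q,\qquad|\partial_pN_\ell|\le C\sqrt{N_\ell}\,\norm p.
\end{equation}
The second bound follows from the first because $N_\ell$ is non-negative on the whole space. For $\ell\ge3$ we also have
\begin{equation}\label{eq:d}
\norm{dy}_\infty\le\sqrt{N_\ell(y)}+2\tau_m.
\end{equation}

\smallskip\noindent\emph{The functions $G_\ell$.} Let $\vartheta>0$ be a small absolute constant. For $\Lambda$ large enough, there is a $C^2$ function $\chi:\R\to[0,1]$ with $\chi(t)=1$ for $t\le1$, $\chi(t)=0$ for $t\ge\Lambda/2$, and $|t\chi'(t)|+|t^2\chi''(t)|\le\vartheta$. (Take a fixed smooth cutoff evaluated at $\log t/\log(\Lambda/2)$.) Define
\begin{align*}
G_2(y)&=H_2(y)+\alpha\bigl(S(y)^2-\phi_{3\tau}(S(y))\bigr),\\
G_\ell(y)&=\frac14\sum_aG_{\ell-1}(T_ay)+\chi\bigl(N_\ell(y)/\tau_\ell^2\bigr)E_\ell(y).
\end{align*}

\smallskip\noindent\emph{Proof of (i).} We show by induction that $G_\ell$ has non-negative second partial derivatives and that
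\begin{equation}\label{eq:zone}
G_\ell(y)=Q_\ell(y)\quad\text{whenever }N_\ell(y)\le\tau_\ell^2.
\end{equation}
For $\ell=2$, the second partial derivatives are $2\nu_2(v,v')+\alpha(2-\phi_{3\tau}'')v_2v'_2\ge0$. If $N_2(y)\le\tau^2$, then $|S(y)|\le3\tau$, which gives (\ref{eq:zone}).

Let $\ell\ge3$. On the open set $\{N_\ell>\Lambda\tau_\ell^2/2\}$, the last term of $G_\ell$ vanishes. The second partial derivatives are non-negative there by induction, since each $T_a$ has non-negative coefficients.

On the open set $\{N_\ell<\Lambda\tau_\ell^2\}$, we have $N_{\ell-1}(T_ay)<\tau_{\ell-1}^2$ for all $a$. By induction,
\[ G_\ell(y)=\tilde Q_\ell(y)+X(y)E_\ell(y),\qquad\text{where }X=\chi(N_\ell/\tau_\ell^2). \]
This proves (\ref{eq:zone}). For $p,q\ge0$, the derivative $\partial_p\partial_qG_\ell(y)$ is the sum of
\[ 2XQ_\ell(p,q)+2(1-X)\tilde Q_\ell(p,q)\ \ge\ c\norm p\norm q \]
and
\begin{equation}\label{eq:extra}
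2(\partial_pX)E_\ell(y,q)+2(\partial_qX)E_\ell(y,p)+(\partial_p\partial_qX)E_\ell(y).
\end{equation}
The expression (\ref{eq:extra}) vanishes unless $N_\ell\ge\tau_\ell^2$. In that case (\ref{eq:d}) gives $\norm{dy}_\infty\le3\sqrt{N_\ell}$. By (\ref{eq:E}) and (\ref{eq:N}),
\begin{align*}
|E_\ell(y,q)|&\le C\sqrt{N_\ell}\,\norm q, & |E_\ell(y)|&\le CN_\ell,\\
|\partial_pX|&\le C\vartheta\norm p/\sqrt{N_\ell}, & |\partial_p\partial_qX|&\le C\vartheta\norm p\norm q/N_\ell.
\end{align*}
Thus (\ref{eq:extra}) is at most $C\vartheta\norm p\norm q$ in absolute value, where $C$ does not depend on $\vartheta$ or $\Lambda$. For small enough $\vartheta$, we get $\partial_p\partial_qG_\ell\ge0$. This fixes $\vartheta$ and $\Lambda$ and completes the induction.

\smallskip\noindent\emph{Proof of (ii).} We have $|G_2(y)-H_2(y)|\le12\alpha\tau|S(y)|\le C\tau\norm y_\infty$. By (\ref{eq:E}) and (\ref{eq:d}), the last term of $G_\ell$ is at most $C\tau$ in absolute value. By Lemma~\ref{lem:graph}(b) and induction, $|G_m(y)-H_m(y)|\le C^m\tau$ for $\norm y_\infty\le2$. We choose $\tau=\xi C^{-m}$, so that $\tau_m\ge\xi c^m$.

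\smallskip\noindent\emph{Proof of (iii).} Let $C_1\ge2$ bound the $\ell_\infty$ operator norms of all the maps $T_a$. Let $\delta_\ell=\tau_mC_1^{-\ell}$ and $\delta=\delta_m$. First,
\begin{equation}\label{eq:Nzero}
N_\ell(y)=0\quad\text{whenever }\dist(y,V_1)<\delta_\ell.
\end{equation}
For $\ell=2$ this holds because $|S(y)|\le4\delta_2\le\tau_m$. For $\ell\ge3$ it follows by induction, since $\norm{dy}_\infty\le2\delta_\ell\le\tau_m$ and $\dist(T_ay,V_1)<\delta_{\ell-1}$.

We now show by induction on $j$ that, if $j+2\le\ell\le m$ and $\dist(y,V_j)<\delta_\ell$, then both $N_\ell$ and $G_\ell$ take the same values at $y$ and $P_{j+1}y$. For $j=1$, the point $P_2y$ is also at distance less than $\delta_\ell$ from $V_1$. So $N_\ell$ vanishes at both points by (\ref{eq:Nzero}), and (\ref{eq:zone}) gives
\[ G_\ell(y)=Q_\ell(y)=Q_\ell(P_2y)=G_\ell(P_2y). \]
For $j\ge2$, we have $\dist(T_ay,V_{j-1})<\delta_{\ell-1}$. By induction, $N_{\ell-1}$ and $G_{\ell-1}$ take the same values at $T_ay$ and at $P_jT_ay=T_aP_{j+1}y$. The other ingredients of $N_\ell$ and $G_\ell$ depend only on $dy=dP_{j+1}y$. This completes the proof.
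\end{proof}

\subsection{The hard instance}

Let $m=r+2$, and drop the subscript $m$ from $\nu,\pi,H,\beta$. Let $\mu$ be the smallest positive entry of $\nu$, and set
\[ \eta=\tfrac14\min\{\mu,|\beta|\},\qquad\gamma=\eta|\beta|\ge c^m. \]
Let $b\in V_1$ be the function $b(v)=v_1$. The unperturbed objective is
\[ F(y)=2\E_\pi[y]-2H(y)+2\eta H(b,y). \]
Its first two terms equal $2\E_\nu[y(v)(1-y(v'))]$, the fractional cut value.

\begin{lemma}\label{lem:gap}
The function $F$ is non-negative on $[0,1]^{\Omega_m}$. It equals $1+\gamma$ at one of the two indicator functions $\mathbb{I}[v_m=\pm1]$, and it is at most $1/2+\gamma/8$ on $V_{m-1}$.
\end{lemma}
\begin{proof}
Let $y\in[0,1]^{\Omega_m}$, let $y_\pm=\E_\pi[y\mid v_m=\pm1]$, and let $\bar y=(y_++y_-)/2=\E_\pi[y]$. When $v_m\ne v'_m$, we have $\nu(v,v')\ge\mu\pi(v)\pi(v')$. So the cut value is at least
\[ \tfrac\mu2\bigl(y_+(1-y_-)+y_-(1-y_+)\bigr)\ge\mu\bar y(1-\bar y). \]
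Since $H(b,1)=0$, we have $|H(b,y)|\le\min\{\bar y,1-\bar y\}\le2\bar y(1-\bar y)$. As $4\eta\le\mu$, it follows that $F(y)\ge0$.

For $y=\mathbb{I}[v_m=\pm1]$, the cut value is $1$ and $H(b,y)=\mp\beta/2$. One of the two signs gives $F(y)=1+\gamma$.

Finally, let $y=1/2+p$ with $p\in V_{m-1}$. By Lemma~\ref{lem:graph}(d),
\[ F(y)=\frac12-2H(p)+2\eta H(b,p)=\frac12-2H\Bigl(p-\frac{\eta b}2\Bigr)+\frac{\eta^2}2H(b)\le\frac12+\frac{\eta^2}2\le\frac12+\frac\gamma8.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\xi=\gamma/16$. Take $G$ and $\delta$ from Lemma~\ref{lem:hide} with error $\xi/4$, and decrease $\delta$ if necessary so that $\delta\le\xi/24$. We still have $\delta\ge c^m$. Let
\[ \hat F(y)=2\E_\pi[y]-2G(y)+2\eta H(b,y)+\xi. \]
On $[-2,2]^{\Omega_m}$, we have $F+\xi/2\le\hat F\le F+3\xi/2$, and $F$ is $12$-Lipschitz in $\ell_\infty$. By Lemmas~\ref{lem:graph}(a) and~\ref{lem:hide}(iii),
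\begin{equation}\label{eq:hidden}
\hat F(y)=\hat F(P_{j+1}y)\quad\text{if }1\le j\le r\text{ and }\dist(y,V_j)<\delta.
\end{equation}

Give each element $i\in V$ an independent type drawn from $\pi$. For $x\in[0,1]^n$, define
\[ y_x(v)=\frac1{n\pi(v)}\sum_{i\text{ of type }v}x_i,\qquad f(x)=\hat F(y_x). \]
By Lemma~\ref{lem:hide}(i), $f$ is DR-submodular. The set function instance is its restriction to $\{0,1\}^n$.

Call the instance \emph{balanced} if $\norm{y_{\ones}-1}_\infty<\delta$. In that case $0\le y_x\le1+\delta$ for all $x$. Since $12\delta\le\xi/2$, Lemma~\ref{lem:gap} shows that a balanced instance has the following properties:
\begin{itemize}
\item $f\ge0$;
\item $f(\ones_O)\ge1+\gamma$, where $O$ is the set of elements whose last sign has the appropriate value;
\item $f(x)\le1/2+\gamma/8+2\xi=1/2+\gamma/4$ whenever $\dist(y_x,V_{m-1})<\delta$.
\end{itemize}

Let $\mathcal F_j$ denote the first $j$ signs of all the types. For fixed $x$, the value of $P_jy_x$ at $v$ is the sum of $x_i$ over the elements whose types begin with $(v_1,\dots,v_j)$, divided by $n$ times the probability of that prefix. So $P_jy_x$ is determined by $\mathcal F_j$, and it equals $\E[y_x\mid\mathcal F_j]$. Given $\mathcal F_j$, the number $y_x(v)$ is a sum of $n$ independent terms in $[0,1/(n\pi(v))]$. By Hoeffding's inequality, every $x$ determined by $\mathcal F_j$ satisfies
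\begin{equation}\label{eq:hoeffding}
\Pr[\dist(y_x,V_j)\ge\delta]\le\sum_v2e^{-2n\pi(v)^2\delta^2}\le2^{m+1}e^{-\sqrt n},
\end{equation}
provided that $c_0$ is small enough. The same bound holds for the probability that the instance is not balanced.

Fix the random bits of the algorithm. We may assume that it respects its limits on rounds and queries whatever answers it receives. Consider a simulation in which the queries of round $j$ are answered with the value and gradient of $x\mapsto\hat F(P_{j+1}y_x)$. These answers depend on the instance only through $\mathcal F_{j+1}$. By induction, the queries of round $j$ are determined by $\mathcal F_j$, and the output is determined by $\mathcal F_{r+1}=\mathcal F_{m-1}$.

We apply (\ref{eq:hoeffding}) and a union bound. For large $n$, the following holds except with probability $\gamma/32$: the instance is balanced, every query $x$ of round $j$ has $\dist(y_x,V_j)<\delta$, and the output $x$ has $\dist(y_x,V_{m-1})<\delta$. In this event, (\ref{eq:hidden}) holds in a neighborhood of each query. The simulated values and gradients are then the true ones, so the real execution coincides with the simulation. Its ratio is at most
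\[ \frac{1/2+\gamma/4}{1+\gamma}\le\frac12-\frac\gamma8. \]
Conditioned on the instance being balanced, the exceptional event has probability at most $\gamma/16$. Hence the expected ratio is at most $1/2-\gamma/16$. Averaging over the random bits, some balanced instance has expected ratio at most $1/2-\gamma/16$. Finally, $\gamma/16\ge c^{r+2}\ge2^{-r/c_0}$ for small enough $c_0$.
\end{proof}

\appendix

\section{Proof of Theorem~\ref{thm:upper}(b)}

We use the notation of Section~\ref{sec:algorithm}, and we write $S+i$ and $S-i$ for adding and removing an element. We replace the shrinking of the cube by a random restriction. Independently, each element is forced in with probability $\eps$, forced out with probability $\eps$, and left free otherwise. Let $X$ be the set of elements forced in, and let $Y$ be the set of elements not forced out. Let $\tilde f$ be the multilinear extension of $S\mapsto f(X\cup S)$ on the free elements $Y\setminus X$. By Lemma~\ref{lem:basic}(b), applied to the multilinear extension of $f$,
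\begin{equation}\label{eq:restrict}
\E f(X\cup(S\cap Y))\ge(1-2\eps)f(S)\qquad\text{for all }S\subseteq V.
\end{equation}

For a free element $i$, let $\Gamma_i=\max\{f(X+i)-f(X),\,f(Y-i)-f(Y)\}$. These numbers are computed in one round. Every marginal value of $i$ in the restricted function lies in $[-\Gamma_i,\Gamma_i]$.

We claim that $\E\sum_i\Gamma_i\le2M/\eps$. The quantity $\Delta_i=\max\{f(X+i)-f(X-i),0\}$ is independent of the event $i\in X$. Therefore $\E\sum_{i\in V}\Delta_i=\eps^{-1}\E\sum_{i\in X}\Delta_i$. For $T=\{i\in X:\Delta_i>0\}$, submodularity gives $\sum_{i\in X}\Delta_i\le f(T)-f(\emptyset)\le M$. The same argument applied to $S\mapsto f(V\setminus S)$ bounds the terms involving $Y$, and the claim follows.

We drop the elements with $\Gamma_i=0$, define $g$ by (\ref{eq:g}), and run the algorithm in Figure~\ref{fig:algo}. The contribution of the quadratic term to $A$ and $B$ is known exactly. The contribution of $\tilde f$ to $A_i$ is
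\[ \E[f(X\cup(S+i))-f(X\cup(S-i))], \]
where $t$ is uniform in $[0,1]$ and $S$ contains each free element $l$ independently with probability $tz_l$. The formula for $B_i$ is analogous. Since $w_i\ge\eps^2\Gamma_i$, a $j$-estimate requires only additive accuracy $2^{-j}\eps^2\Gamma_i/8$. By Hoeffding's inequality and a union bound, $O(4^j\eps^{-4}\log(n/\eps))$ fresh samples per estimate make all estimates valid with probability at least $1-\eps$. Each sample costs $O(n)$ queries, and $\sum_k\sum_{j\le J_k}4^j=O(\eps^{-2})$. This gives the stated query bound.

We choose $k$ with probability proportional to $p_k$, round $z(s^k)$ independently, and add $X$. If an invalid estimate makes the algorithm undefined, we return any set. Invalid estimates cost at most $\eps M$ in expectation. By Lemma~\ref{lem:guarantee} and (\ref{eq:g}), the expected value given $X$ and $Y$ is at least
\[ \frac12\max\tilde f+\frac{f(X)+f(Y)}4-O\Bigl(\eps M+\eps^2\sum_i\Gamma_i\Bigr). \]
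We take expectations and apply (\ref{eq:restrict}) to an optimal set, to $\emptyset$, and to $V$. Dividing $\eps$ by a constant completes the proof. \qed

\section{Proof of Theorem~\ref{thm:upper}(c)}

We guess one coordinate, so that the term $f(\zeros)/4$ in the guarantee pays for the loss of $\eps M$. All $n$ guesses are run in parallel, and one more round selects the best output.

\smallskip\noindent
{\bf Set functions.} Apply part (b) with $\eps=1/(4n)$ to each function $S\mapsto f(S+i)$, and include $\emptyset$ among the candidates. Suppose that $\emptyset$ is not optimal, and let $O$ be an optimal set. By submodularity and non-negativity, some $i\in O$ has $f(\{i\})\ge M/n$. The run for this $i$ has expected value at least $(1/2-\eps)M+M/(4n)=M/2$.

\smallskip\noindent
{\bf DR-submodular functions.} Let $\delta=1/(4n)$ and $\eps=1/(16n^2)$. For each $i$, apply part (a) to $f$ on the box $[\delta\ones_{\{i\}},\ones]$, rescaled to the unit cube. If $M_i\le M$ is the maximum on this box, the run returns a value of at least $M_i/2+f(\delta\ones_{\{i\}})/4-\eps M$.

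Let $o$ be a maximizer of $f$. Since $f(o)\le\sum_if(o_i\ones_{\{i\}})$, some $i$ has $f(o_i\ones_{\{i\}})\ge M/n$. We apply Lemma~\ref{lem:basic}(a) in each of two cases.
\begin{itemize}
\item If $o_i\ge\delta$, then $M_i=M$ and $f(\delta\ones_{\{i\}})\ge\delta M/n=4\eps M$. The value is at least $M/2$.
\item If $o_i<\delta$, then $M_i\ge f(o\vee\delta\ones_{\{i\}})\ge(1-\delta)M$ and $f(\delta\ones_{\{i\}})\ge(1-\delta)M/n\ge3M/(4n)$. The value is at least $M\bigl(\frac12-\frac1{8n}+\frac3{16n}-\eps\bigr)\ge M/2$.
\end{itemize}
In both settings $1/\eps$ is polynomial in $n$, so the algorithm uses $O(\log n)$ rounds and polynomially many queries. \qed

\end{document}
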